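\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\title{Descent and strong approximation for varieties\\ with many automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\def\A{{\bf A}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\G{{\bf G}}
\def\O{{\cal O}}
\def\X{{\cal X}}
\def\E{{\cal E}}
\def\F{{\cal F}}
\def\U{{\cal U}}
\def\Si{\Sigma}
\def\Ga{\Gamma}
\def\kbar{{\bar k}}
\def\ov{\overline}
\def\br{{\rm Br}}
\def\pic{{\rm Pic}}
\def\fin{{\rm fin}}
\def\dem{\paragraph{Proof}}
\def\rem{\paragraph{Remark}}
\def\rems{\paragraph{Remarks}}
\def\enddem{\hfill$\square$\vskip 3mm}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study varieties over a number field that are homogeneous under a group generated by one connected linear group and any number of simply connected groups with strong approximation. This group may be infinite-dimensional, and the variety may have non-constant invertible functions. If there is a rational point, we prove that the adelic closure of the rational points is open in the finite descent set. It is open in the Brauer--Manin set if and only if the geometric fundamental group is abelian, and open in the whole adelic space if and only if this group is trivial.
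\end{abstract}

\medskip

The basic problem about integral points on a smooth variety $X$ over a number field $k$ is to describe the closure $\ov{X(k)}$ of $X(k)$ in the space $X(\A_f)$ of finite adelic points. This closure lies in the {\it Brauer--Manin set} $X(\A_f)^\br$, and in the {\it finite descent set} $X(\A_f)^\fin$ cut out by torsors under finite groups. Harari and Skorobogatov \cite{HS} showed that the Brauer group accounts for all torsors under groups of multiplicative type, even when $X$ has non-constant invertible functions. They also pointed out that their applications to strong approximation do not reach such varieties.

Much is known when an algebraic group acts transitively on $X$. The theorem of Kneser and Platonov was extended to tori by Harari \cite{Ha08}, and to homogeneous spaces by Colliot-Th\'el\`ene and Xu \cite{CTX}, Borovoi and Demarche \cite{BD}, and Demeio \cite{Dio}. Demarche \cite{Dem} showed that the Brauer group can be insufficient when the stabiliser is finite and non-abelian. All these results depend on the Galois cohomology of the stabiliser.

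Many more varieties are homogeneous under a group {\it generated} by algebraic groups, for instance the smooth flexible varieties of \cite{AFKKZ}. The stabiliser is then infinite-dimensional, and this method is not available. We show that, up to finitely many congruence conditions, the fundamental group still determines $\ov{X(k)}$. Our results concern the varieties that we call {\it elliptic over a torus}. They include the varieties of the abstract, and all varieties with a dominating spray over $k$ in the sense of Gromov. For such a variety with $X(k)\neq\emptyset$, Theorem \ref{main} says that
\begin{itemize}
\item $\ov{X(k)}$ is open in $X(\A_f)^\fin$;
\item $\ov{X(k)}$ is open in $X(\A_f)^\br$ if and only if $\pi_1(\ov X)$ is abelian;
\item $\ov{X(k)}$ is open in $X(\A_f)$ if and only if $\pi_1(\ov X)$ is trivial.
\end{itemize}
The necessity of the last condition goes back to Minchev \cite{Mi}, see also \cite{Ha00}. Our theorem falls short of saying that the \'etale Brauer--Manin obstruction is the only one. It assumes a rational point, and on a given integral model it leaves finitely many congruence classes to be examined (Corollary \ref{model}).

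Section \ref{one} contains the geometric input. On a simply connected elliptic variety, a long enough composition of sprays joins {\it any} two points by a geometrically integral family (Theorem \ref{join}). The Lang--Weil estimates can then replace Lang's theorem for the stabiliser. Composed sprays are due to Gromov \cite{Gr}. For Gromov's sprays, Kusakabe \cite{Ku} constructed surjections from affine spaces and proved the finiteness of the fundamental group. The study of Stein factorisations of long chains follows the ideas of Koll\'ar \cite{Ko}. Iterated rational curves were used for weak approximation on surfaces by Swinnerton-Dyer \cite{SD} and by Demeio, Streeter and Winter \cite{DSW}.

Section \ref{two} brings in the torus. The main theorem is proved in Section \ref{three}, using the descent theory of \cite{HS}. In Section \ref{four} we apply it to integral points, and we extend the strong approximation theorem of Nori and Weisfeiler to orbits of certain groups of non-linear automorphisms.

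\smallskip

Throughout, $\O$ is the ring of integers of $k$, $\kbar$ is an algebraic closure of $k$, $\ov X=X\times_k\kbar$, and $X$ is smooth and geometrically integral. The letter $v$ denotes a finite place, and $\Si$ a finite set of finite places.

\section{Sprays and their fibres}\label{one}

Call a connected linear $k$-group $G$ {\it admissible} if it is an extension of a semisimple simply connected group by a unipotent group, and each almost $k$-simple factor of the semisimple quotient is non-compact at some archimedean place. The basic example is $\G_a$. If $G$ is admissible, then $\ov G$ is simply connected, and $G(k)$ is dense in $G(\A_f)$ by \cite[Thm.~7.12]{PR}. Admissibility is preserved by finite extensions of $k$.

\begin{defi}{\rm
An {\it elementary spray} on $X$ consists of a morphism $p:E\to X$ and a morphism $s:E\to X$ with $s\circ e={\rm id}_X$. Here $p$ is either a vector bundle with zero section $e$, or the projection $X\times G\to X$ with unit section $e$, where $G$ is admissible.

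The {\it composition} of $(E,p,s,e)$ and $(E',p',s',e')$ is $E\times_{s,X,p'}E'$, with the maps $p\circ{\rm pr}_1$ and $s'\circ{\rm pr}_2$ and the section $(e,e')$. A {\it spray} is a finite composition of elementary sprays. It is {\it dominating} if
$$\Phi=(p,s):E\longrightarrow X\times X$$
is smooth along $e(X)$. We call $X$ {\it elliptic} if it has a dominating spray.}
\end{defi}

All these data are defined over $k$. We write $E_x=p^{-1}(x)$, and $E^n$ for the composition of $n$ copies of $E$. A spray is dominating if and only if $s:E_x\to X$ is a submersion at $e(x)$ for each geometric point $x$. Equivalently, the tangent directions of its elementary factors span every tangent space of $X$. If only vector bundles are allowed, this is the usual notion of (sub)ellipticity.

\begin{lem}\label{basic}
Let $E$ be a spray on $X$.

{\rm (i)} The morphism $p$ is smooth, and its geometric fibres are integral and simply connected. If $x\in X(k)$, then $E_x(k)$ is dense in $E_x(\A_f)$.

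{\rm (ii)} If $Y\to X$ is finite and \'etale, then $s$ lifts to a spray $Y\times_{X,p}E\to Y$ on $Y$. The lift is dominating if $E$ is dominating.
\end{lem}

\dem
(i) The variety $E_x$ is obtained from a point by repeatedly passing to a vector bundle or to a product with an admissible group. Both operations preserve the stated properties.

(ii) We may assume that $E$ is elementary. Then $e$ induces an isomorphism of fundamental groups. The coverings $p^*Y$ and $s^*Y$ of $E$ both restrict to $Y$ along $e$, so this identification extends to an isomorphism $p^*Y\simeq s^*Y$. This gives the lift. The last statement holds because $Y\to X$ is \'etale.
\enddem

\begin{prop}\label{stein}
Let $D$ be a dominating spray on $X$. Then $\pi_1(\ov X)$ is finite. If it is trivial, then for all large $n$ the generic fibre of $\Phi:D^n\to X\times X$ is geometrically integral.
\end{prop}

\dem
Let $\Omega$ be an algebraically closed field containing $\kbar$, and let $x\in X(\Omega)$. We work over $\Omega$, which does not change the geometric fundamental group. Put $V_n=(D^n)_x$. This is a smooth, integral, simply connected variety with a dominant morphism $s_n:V_n\to X$. Let $Z_n$ be the normalisation of $X$ in the algebraic closure of $\Omega(X)$ in $\Omega(V_n)$. Then $s_n$ factors as
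$$V_n\longrightarrow Z_n\longrightarrow X,$$
where the second map is finite and the first has geometrically integral generic fibre.

The section $e$ embeds $V_n$ into $V_{n+1}=V_n\times_X D$, and $s_{n+1}$ restricts to $s_n$. The resulting map $V_n\to Z_{n+1}$ factors through a finite surjective $X$-morphism $Z_n\to Z_{n+1}$. Hence the degree of $Z_n/X$ is non-increasing. Take $n$ so large that it has stabilised, and identify $Z_n=Z_{n+1}=Z$.

We claim that the spray lifts to $Z$. The variety $Z\times_{X,p}D$ is normal and integral. The map $V_{n+1}\to Z\times_X D$ is a base change of $V_n\to Z$ by a dominant morphism, so its generic fibre is geometrically integral. Thus the function field of $Z\times_X D$ is algebraically closed in $\Omega(V_{n+1})$. It contains $s_{n+1}^*\Omega(X)$, hence it contains $\Omega(Z_{n+1})$. By normality we obtain a morphism
$$\tilde s:Z\times_X D\longrightarrow Z$$
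which lifts $s$. Its restriction to the section $Z$ is the identity, as one sees by composing with the dominant map $V_n\to Z$.

Let $z\in Z(\Omega)$ lie over $y\in X(\Omega)$. The map $\tilde s(z,\cdot):D_y\to Z$ sends $e(y)$ to $z$, and its composition with $Z\to X$ is smooth at $e(y)$. So $Z\to X$ has a section through $z$ over an \'etale neighbourhood of $y$. In other words, the finite homomorphism of henselian local rings $\O^h_{X,y}\to\O^h_{Z,z}$ has a retraction. Since $Z$ is normal, both rings are domains of the same dimension, so the retraction is an isomorphism. Therefore $Z\to X$ is \'etale.

As $V_n$ is simply connected, $s_n$ lifts to every connected finite \'etale covering $Y$ of $X$, and the lift factors through $Z$. Thus $Z$ is the universal covering of $X$, and $\pi_1(\ov X)$ is finite. If this group is trivial, then $Z=X$, so the generic fibre of $s_n$ is geometrically integral. The last statement follows on taking $x$ to be a geometric generic point of $X$.
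\enddem

\begin{theo}\label{join}
Let $D$ be a dominating spray on $X$, and assume $\pi_1(\ov X)=1$. For all large $m$ there is an open subset $W$ of $E=D^m$ such that $\Phi:W\to X\times X$ is smooth and surjective, with geometrically integral fibres.
\end{theo}

\dem
Let $D'\subset D$ be the open set where $\Phi$ is smooth. It contains $e(X)$. The fibres of $p:D'\to X$ are non-empty open subsets of the $D_x$, so they are geometrically integral. The morphism $s:D'\to X$ is smooth and has the section $e$. The union $D''$ of the connected components of its fibres that meet $e(X)$ is open in $D'$ by \cite[15.6.5]{EGA}. The fibres of $s:D''\to X$ are geometrically integral.

Put $n=m-2$. By Proposition \ref{stein} there is a dense open set $U\subset X\times X$ whose inverse image $M\subset D^n$ is smooth over $U$ with non-empty geometrically integral fibres. Define
$$W=D'\times_X M\times_X D''\subset D^{m}.$$
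The restriction of $\Phi$ to $W$ is the composition
$$W\stackrel{a}{\longrightarrow}D'\times D''\stackrel{p\times s}{\longrightarrow}X\times X,$$
where $a$ is the base change of $M\to X\times X$ by $s\times p:D'\times D''\to X\times X$. Both maps are smooth.

Let $(x,y)$ be a geometric point of $X\times X$, and let $C$ be the fibre of $p\times s$ over it. Then $C$ is integral. Since $\Phi$ is smooth on $D'$, the map $s\times p:C\to X\times X$ is smooth, so its image meets $U$. Hence the fibre of $W$ over $(x,y)$ is smooth over a non-empty open subset of $C$, with non-empty geometrically integral fibres. It is therefore non-empty and integral.
\enddem

\begin{cor}\label{local}
In the situation of Theorem $\ref{join}$ there are a finite set $\Si$ and models $\X$ and $\E$ of $X$ and $E$ over $\O_\Si$ with the following property. For every finite extension $K/k$ and every finite place $w$ of $K$ not above $\Si$, the map
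$$\Phi:\E(\O_w)\longrightarrow\X(\O_w)\times\X(\O_w)$$
is surjective. If $X(k)\neq\emptyset$, then $\Si$ can be chosen so that $\X(\O_{K,\Si})$ is dense in $\prod_{w\nmid\Si}\X(\O_w)$ for every such $K$.
\end{cor}

\dem
Spread out $W\to X\times X$ to a smooth surjective morphism of $\O_\Si$-schemes with geometrically integral fibres. By the Lang--Weil estimates there is a bound such that every fibre over a finite field of larger cardinality has a rational point. Add to $\Si$ the places whose norm does not exceed this bound. The first statement now follows from Hensel's lemma.

For the second statement, enlarge $\Si$ so that $\X(\O_\Si)$ contains a point $x$. Then $s$ maps $\E_x(\O_w)$ onto $\X(\O_w)$, and we apply Lemma \ref{basic} (i) over $K$.
\enddem

\rem The archimedean condition on admissible groups has been used only for the density statements in Lemma \ref{basic} and Corollary \ref{local}.

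\section{Varieties fibred over a torus}\label{two}

An elliptic variety has finite geometric fundamental group, so its invertible functions are constant. The following class has neither restriction.

\begin{defi}\label{overtorus}{\rm
Assume $X(k)\neq\emptyset$. We say that $X$ is {\it elliptic over a torus} if there are a $k$-torus $T$ acting on $X$, a homogeneous space $B$ of $T$, and a $T$-equivariant morphism $q:X\to B$ whose fibres over $k$-points are geometrically integral and elliptic.}
\end{defi}

The morphism $q$ is smooth, by equivariance. The torus is allowed to be trivial.

\begin{prop}\label{homog}
Let $G_1,\ldots,G_r$ be admissible groups, and let $H$ be a connected linear $k$-group whose almost $k$-simple factors are each non-compact at some archimedean place. Suppose that these groups act on $X$, and that the subgroup of ${\rm Aut}(\ov X)$ which they generate is transitive on $X(\kbar)$. If $X(k)\neq\emptyset$, then $X$ is elliptic over a torus. If $H=1$, then $X$ is elliptic.
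\end{prop}

No compatibility between the actions is required.

\dem
The group $H$ is generated by a maximal $k$-torus, by its unipotent radical, and by the image of the simply connected cover of the derived group of a Levi subgroup. The last two groups are admissible, so we may assume that $H=T$ is a torus. Let ${\cal G}$ be the group generated by $T(\kbar)$ and the $G_i(\kbar)$. Let ${\cal N}$ be the normal subgroup generated by the $G_i(\kbar)$. Then ${\cal G}=T(\kbar){\cal N}$, so $T(\kbar)$ permutes the ${\cal N}$-orbits transitively.

Let $x\in X(\kbar)$. Consider the maps
$$\mu:G'_1\times\cdots\times G'_m\to\ov X,\qquad (g_1,\ldots,g_m)\mapsto g_1\cdots g_mx,$$
where each $G'_j$ is a ${\cal G}$-conjugate of some $\ov G_i$. Choose one for which the closure $F$ of the image has maximal dimension. Adding a factor on the left cannot enlarge the irreducible set $F$, so $F$ is ${\cal N}$-stable. The orbit ${\cal N}x$ contains a dense open subset of $F$, hence is open in $F$. All orbits have the same dimension, so ${\cal N}x=F$. Thus the orbits are closed, smooth and irreducible.

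By generic smoothness of $\mu$, the vector fields $g_*\xi$, where $g\in{\cal G}$ and $\xi\in{\rm Lie}\,G_i$, span the tangent space of $F$ at some point. By ${\cal G}$-invariance they span the tangent space to the orbit at every point of $\ov X$. The value of $g_*\xi$ at a point depends algebraically on the letters of the word $g$, and $k$-points are Zariski dense in $T$ and the $G_i$. So it is enough to use words in $k$-points. By quasi-compactness, finitely many words suffice. The corresponding conjugate actions of the $G_i$ are elementary sprays over $k$. Their composition is dominating on each orbit that is defined over $k$. This settles the case $H=1$.

Now take $x\in X(k)$. Then $F$ and its stabiliser $S\subset T$ are defined over $k$. The pairs $(y,tS)$ with $t^{-1}y\in F$ form an irreducible closed subset of $X\times T/S$ that maps bijectively to $X$. By Zariski's main theorem it is the graph of a morphism $q:X\to T/S$. This morphism is equivariant, and its fibres are the ${\cal N}$-orbits.
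\enddem

\rems 1. The proposition covers homogeneous spaces of $H$ with arbitrary stabilisers. It also covers smooth affine varieties whose tangent spaces are spanned by locally nilpotent vector fields over $k$. Every smooth flexible variety over $\kbar$ has such a form over some number field. See \cite{AFKKZ} for many examples. The simplest ones that are not homogeneous spaces are the surfaces $uv=f(y)$, with $f$ separable of degree at least $3$.

2. Definition \ref{overtorus} is wider than the hypothesis of the proposition, because sprays need not come from automorphisms. See \cite{DKZ} for examples.

\medskip

Let $X$ be elliptic over a torus, and let $R$ be the quotient of $T$ that acts faithfully on $B$. After replacing $T$ by a subtorus, we can and shall assume that $\varphi:T\to R$ is an isogeny. A point $x\in X(k)$ identifies $B$ with $R$ so that $q(x)=1$. We then write
$$F=q^{-1}(1),\qquad \Pi=\pi_1(\ov X,x),\qquad N=\pi_1(\ov F,x),\qquad \Lambda_R=\pi_1(\ov R,1)=\varprojlim R[n](\kbar).$$
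The Galois group of $k$ acts on these three groups.

\begin{lem}\label{pi}
The group $N$ is finite, and $1\to N\to\Pi\to\Lambda_R\to1$ is exact.
\end{lem}

\dem
Finiteness is given by Proposition \ref{stein}. The action map $T\times F\to X$ is the pull-back of the \'etale covering $\varphi$ by $q$, and $\ov T\times\ov F$ is connected. Hence $\Pi$ surjects onto $\Lambda_R/\Lambda_T$, and the inverse image of $\Lambda_T$ in $\Pi$ is $\pi_1(\ov T\times\ov F)=\Lambda_T\times N$. The lemma follows.
\enddem

For a $k$-torus $R$ let $K_R$ be the maximal compact subgroup of $R(\A_f)$. It is open. Put $R(\O)=R(k)\cap K_R$, and let $C_R$ be the closure of $R(\O)$ in $K_R$. The group $R(\O)$ is finitely generated. Chevalley's theorem \cite{Ch}, applied over a splitting field, says that $K_R$ induces the profinite topology on $R(\O)$. Thus $C_R=R(\O)\otimes\widehat\Z$.

Since $\varphi$ is an isogeny, $\varphi(T(\O))$ has finite index in $R(\O)$. We shall use two consequences:

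\smallskip
(T1) there is an open subgroup $K'\subset K_R$ with $K'\cap R(k)\subset\varphi(T(\O))$;

(T2) the homomorphism $\varphi:C_T\to C_R$ is open.

\smallskip
The next lemma is well known, cf.~\cite{Ha08}.

\begin{lem}\label{tori}
Let $t=(t_v)\in K_R$ and $c\in H^1(k,\Lambda_R)$. Suppose that $c_v$ is the Kummer class of $t_v$ for every $v$. Then $t\in C_R$. If $t=1$, then $c=0$.
\end{lem}

\dem
Let $L/k$ be a finite Galois extension that splits $R$. A character $\chi$ of $R_L$ sends $c$ to an element $c_\chi\in\varprojlim L^*/L^{*n}$ whose valuations are all zero. Since the class group of $L$ is finite, $c_\chi\in\O_L^*\otimes\widehat\Z$. The image of $c_\chi$ under the injection $\O_L^*\otimes\widehat\Z\to\prod_w\O_w^*$ is $\chi(t)$. Hence $t$ lies in $R(\O_L)\otimes\widehat\Z$. It is ${\rm Gal}(L/k)$-invariant, and $\widehat\Z$ is flat over $\Z$, so $t\in R(\O)\otimes\widehat\Z=C_R$.

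If $t=1$, then every $c_\chi$ is trivial, so $c$ vanishes over $L$. The restriction from $k$ to $L$ is injective, because $H^0(L,\Lambda_R)=0$.
\enddem

\section{Descent and the closure of rational points}\label{three}

A point $(P_v)\in X(\A_f)$ {\it survives} a torsor $Y\to X$ under a finite $k$-group $G$ if there is $\sigma\in H^1(k,G)$ with $[Y](P_v)=\sigma_v$ for all $v$. Let $X(\A_f)^\fin$ be the set of points that survive all such torsors. Only finitely many classes $\sigma$ are unramified outside a given $\Si$, and $[Y](P_v)$ is locally constant in $P_v$. It follows that $X(\A_f)^\fin$ is closed. It contains $X(k)$ and is functorial in $X$.

Fix $x\in X(k)$, and let $\Pi=\pi_1(\ov X,x)$. Each $P_v\in X(k_v)$ defines a class in $H^1(k_v,\Pi)$, that of the torsor of paths from $x$ to $P_v$. We use the following description, due to Harari and Stix \cite{HSt}:
\begin{equation}\label{sections}
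(P_v)\in X(\A_f)^\fin\iff\mbox{these classes come from one class in }H^1(k,\Pi).
\end{equation}
Indeed, a class in $H^1(k,\Pi)$ is a section of the fundamental exact sequence, and provides a class $\sigma$ for each finite torsor. Conversely, suppose that $(P_v)$ survives the pointed coverings of $X$ attached to the finite Galois-stable quotients of $\Pi$. For each quotient the cocycles with the required local classes form a non-empty finite set. Passing to the inverse limit gives a class in $H^1(k,\Pi)$, and compactness of $\Pi$ shows that it has the required localisations.

Let $X(\A_f)^\br$ be the projection of the usual set $X(\A_k)^\br$ to $X(\A_f)$. It is closed, because the archimedean points have finitely many connected components, on which Brauer classes are constant.

\begin{prop}\label{finite}
Let $F$ be an elliptic variety. Then $\ov{F(k)}$ is open in $F(\A_f)^\fin$.
\end{prop}

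\dem
Let $P=(P_v)\in\ov{F(k)}$. In particular $F(k)\neq\emptyset$. By Proposition \ref{stein}, the choice of a $k$-point gives a torsor $Y\to F$ under a finite $k$-group $N$ such that $\ov Y$ is the universal covering of $\ov F$. Choose $\Si_1$ so that $Y$ extends to a torsor under a finite \'etale group scheme over a model $\F/\O_{\Si_1}$, and $P_v\in\F(\O_v)$ for $v\notin\Si_1$. Let $\Theta\subset H^1(k,N)$ be the finite set of classes unramified outside $\Si_1$.

Let $D$ be a dominating spray on $F$. By Lemma \ref{basic} (ii) it lifts to each twist $Y^\sigma$, and these twists are geometrically simply connected. Apply Corollary \ref{local} to the $Y^\sigma$ with $\sigma\in\Theta$. We obtain a spray $E=D^m$, a model $\E$, and a set $\Si\supset\Si_1$ with the following property.

\smallskip
(a) If $v\notin\Si$, $\sigma\in\Theta$, and $Q,Q'\in\F(\O_v)$ satisfy $[Y](Q)=[Y](Q')=\sigma_v$, then $(Q,Q')\in\Phi(\E(\O_v))$.

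\smallskip
\noindent Indeed, $Q$ and $Q'$ lift to integral points of $Y^\sigma$. Since $\Theta$ is finite, we can enlarge $\Si$ so that the following also holds.

\smallskip
(b) Two classes of $\Theta$ that agree at all $v\in\Si$ agree at all finite places.

\smallskip
For $v\in\Si$ choose an open neighbourhood $U_v$ of $P_v$ on which $[Y]$ is constant, and such that $U_v\times U_v\subset\Phi(E(k_v))$. This is possible because $\Phi$ is smooth at $e(P_v)$. If $v\notin\Si_1$, we also require $U_v\subset\F(\O_v)$. Put
$$\U=\prod_{v\in\Si}U_v\times\prod_{v\notin\Si}\F(\O_v),$$
and choose $x\in F(k)\cap\U$.

Let $Q\in\U\cap F(\A_f)^\fin$, and let $\sigma\in H^1(k,N)$ have the localisations $[Y](Q_v)$. Both $\sigma$ and $[Y](x)$ lie in $\Theta$. They agree on $\Si$, hence at all finite places by (b). By (a) and the choice of the $U_v$, the point $Q$ is the image under $s$ of a point of $E_x(\A_f)$. By Lemma \ref{basic} (i), $Q$ lies in the closure of $s(E_x(k))\subset F(k)$.
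\enddem

\begin{lem}\label{fibre}
Let $X$ be elliptic over a torus, and let $F$ be the fibre of $q$ through $x\in X(k)$. Then $F(\A_f)\cap X(\A_f)^\fin=F(\A_f)^\fin$.
\end{lem}

\dem
One inclusion holds by functoriality. Let $Q\in F(\A_f)\cap X(\A_f)^\fin$, and let $a_v\in H^1(k_v,N)$ be the class of $Q_v$. By (\ref{sections}), the images of the $a_v$ in $H^1(k_v,\Pi)$ come from some $c\in H^1(k,\Pi)$. The image of $c$ in $H^1(k,\Lambda_R)$ is locally trivial, hence trivial by Lemma \ref{tori}. By Lemma \ref{pi}, $c$ comes from some $a\in H^1(k,N)$.

The fibres of $H^1(k_v,N)\to H^1(k_v,\Pi)$ are orbits of $H^0(k_v,\Lambda_R)$, see \cite[I.5.5]{CG}. This group is zero, since $R(k_v)$ has finite torsion. So $a$ localises to $a_v$ for every $v$, and $Q\in F(\A_f)^\fin$.
\enddem

The next lemma is the argument of \cite{Mi} and \cite{Ha00}.

\begin{lem}\label{frob}
Let $x\in X(k)$, and let $Y\to X$ be a geometrically connected torsor under a finite $k$-group $G$, with $[Y](x)$ trivial. Let $g\in G(\kbar)$, $g\neq1$. For infinitely many $v$ the group $G_{k_v}$ is constant, and there is an integral point $Q_v\in X(k_v)$ such that $[Y](Q_v)$ is the class of the unramified homomorphism sending Frobenius to $g$. The adelic point $Q^{(v)}$, equal to $Q_v$ at $v$ and to $x$ elsewhere, does not survive $Y$.
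\end{lem}

Integrality refers to a fixed model, so the points $Q^{(v)}$ tend to $x$ in $X(\A_f)$.

\dem
Let $L/k$ be a finite Galois extension over which $G$ is constant, and let $v$ split completely in $L$. If the norm of $v$ is large, the twist of the reduction of $Y$ by $g$ has a smooth rational point, by the Lang--Weil estimates. Hensel's lemma gives $Q_v$.

Suppose that $\sigma\in H^1(k,G)$ is trivial at all finite places other than $v$. Its restriction to $L$ is the class of a homomorphism, which is trivial by Chebotarev's theorem. Since $v$ splits in $L$, $\sigma_v$ is trivial. So $Q^{(v)}$ does not survive $Y$.
\enddem

\begin{theo}\label{main}
Let $X$ be a smooth and geometrically integral variety over a number field $k$, with $X(k)\neq\emptyset$. Assume that $X$ is elliptic over a torus; for example, $X$ may be as in Proposition $\ref{homog}$.

{\rm (i)} $\ov{X(k)}$ is open in $X(\A_f)^\fin$.

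{\rm (ii)} $\ov{X(k)}$ is open in $X(\A_f)^\br$ if and only if $\pi_1(\ov X)$ is abelian.

{\rm (iii)} $\ov{X(k)}$ is open in $X(\A_f)$ if and only if $\pi_1(\ov X)$ is trivial.
\end{theo}

\dem
(i) The closed sets $\ov{X(k)}$ and $X(\A_f)^\fin$ are stable under $T(k)$, hence under $C_T$. Adelic spaces are first countable, so we may argue with sequences.

Let $P\in\ov{X(k)}$. We first move $P$ into a fibre. Take $K'$ as in (T1), and choose $x\in X(k)$ with $q(P)\in K'q(x)$. Use $x$ to identify $B$ with $R$, and put $F=q^{-1}(1)$. Let $x_n\in X(k)$ tend to $P$. For large $n$ we have $q(x_n)\in K'\cap R(k)$, so $q(x_n)=\varphi(t_n)$ with $t_n\in T(\O)$. Passing to a subsequence, we may assume that $t_n$ tends to some $t\in C_T$. Then $t^{-1}P$ is the limit of the points $t_n^{-1}x_n\in F(k)$. After translating by $t^{-1}$ we may therefore assume that $P\in\ov{F(k)}$.

Now let $Q_n\in X(\A_f)^\fin$ tend to $P$. We must show that $Q_n\in\ov{X(k)}$ for large $n$. The points $q(Q_n)\in R(\A_f)^\fin$ tend to $1$. For large $n$ they lie in $K_R$, hence in $C_R$ by (\ref{sections}) and Lemma \ref{tori}. By (T2), for large $n$ we can write $q(Q_n)=\varphi(u_n)$, where $u_n\in C_T$ tends to $1$. The points $u_n^{-1}Q_n$ lie in $F(\A_f)\cap X(\A_f)^\fin$ and tend to $P$. By Lemma \ref{fibre} they lie in $F(\A_f)^\fin$. By Proposition \ref{finite} they lie in $\ov{F(k)}$ for large $n$. Hence $Q_n\in C_T\cdot\ov{F(k)}\subset\ov{X(k)}$.

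\smallskip
(iii) If $\Pi=1$, then $X(\A_f)^\fin=X(\A_f)$, and we apply (i). Otherwise, apply Lemma \ref{frob} to a non-trivial finite Galois-stable quotient of $\Pi$. It shows that $X(\A_f)^\fin$ is not a neighbourhood of any rational point.

\smallskip
(ii) Suppose that $\Pi$ is abelian. The pointed coverings used in the proof of (\ref{sections}) are then torsors under finite commutative groups. By \cite[Prop.~3.1]{HS}, an adelic point orthogonal to $\br(X)$ survives every torsor under a group of multiplicative type. Hence $X(\A_f)^\br\subset X(\A_f)^\fin$, and openness follows from (i).

Suppose now that $\Pi$ is not abelian. Fix $x\in X(k)$, with fibre $F$. By Lemma \ref{pi}, the commutator subgroup $\Pi'$ is a non-trivial subgroup of $N$. Let $Y\to F$ be the universal covering pointed at $x$. Then $Y'=Y/\Pi'$ is an $F$-torsor under the finite commutative group $S=N/\Pi'$. Apply Lemma \ref{frob} to $Y\to F$ and an element $g\neq1$ of $\Pi'$. We obtain points $Q^{(v)}\in F(\A_f)$ which tend to $x$. By Lemma \ref{fibre} they do not lie in $X(\A_f)^\fin$, hence not in $\ov{X(k)}$. Note that $[Y'](Q_v)=0$.

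It remains to show that, for almost all of these $v$,
\begin{equation}\label{equal}
\alpha(Q_v)=\alpha(x)\ \mbox{ in }\br(k_v)\quad\mbox{for all }\alpha\in\br(X).
\end{equation}
Indeed, $Q^{(v)}$ then lies in $X(\A_f)^\br$, as one sees by taking $x$ at the archimedean places.

The variety $\ov X$ is unirational, being dominated by $\ov T\times\ov F$. Let $X^c$ be a smooth compactification whose boundary is a divisor, and let $\Delta$ be the smooth locus of the boundary. Then $\pic(\ov X)$ is finitely generated and $\br(\ov X^c)$ is finite. By purity, $\br(\ov X)/\br(\ov X^c)$ embeds into $H^1(\ov\Delta,\Q/\Z)$, see \cite[\S3.7]{CTS}. The Galois invariants of the last group are finite, as for any smooth variety over a number field, by the theorem of Katz and Lang \cite[Thm.~1]{KL}. So $\br_1(X)=\ker[\br(X)\to\br(\ov X)]$ has finite index in $\br(X)$.

Let $\br'$ be the kernel of the natural map
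$$\br_1(X)\longrightarrow H^1(k,\pic(\ov X))\longrightarrow H^1(k,\pic(\ov X)/{\rm torsion}).$$
The group on the right is finite, so $\br'$ has finite index in $\br(X)$. Finitely many coset representatives vanish at all integral points over $k_v$ for almost all $v$. It is thus enough to prove (\ref{equal}) for $\alpha\in\br'$.

Since $\kbar[F]^*=\kbar^*$, the type $\lambda:\widehat S\to\pic(\ov F)$ of the geometrically connected torsor $Y'$ is injective. A torsion line bundle on $\ov X$ comes from a character of $\Pi$, and such a character vanishes on $\Pi'$. Hence the restriction map $\pic(\ov X)_{\rm tors}\to\pic(\ov F)$ factors through $\lambda$. For $\alpha\in\br'$ the image of $\alpha|_F$ in $H^1(k,\pic(\ov F))$ is therefore $\lambda_*(a)$ for some $a\in H^1(k,\widehat S)$. By \cite[Thm.~1.4]{HS} this is also the image of $a\cup[Y']$. So $\alpha|_F-a\cup[Y']$ comes from $\br(k)$. As $[Y']$ vanishes at both $Q_v$ and $x$, we get (\ref{equal}).
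\enddem

\section{Application: integral points and thin orbits}\label{four}

\begin{cor}\label{model}
Let $X$ be as in Theorem $\ref{main}$, and let $\X$ be a separated $\O$-scheme of finite type with generic fibre $X$. There is a non-zero ideal ${\mathfrak m}\subset\O$ such that a point $P\in\prod_v\X(\O_v)$ lies in the closure of $\X(\O)$ if and only if

{\rm (a)} $P$ is congruent modulo ${\mathfrak m}$ to a point of $\X(\O)$, and

{\rm (b)} $P\in X(\A_f)^\fin$.

\noindent If $\pi_1(\ov X)$ is abelian, then {\rm (b)} can be replaced by $P\in X(\A_f)^\br$. If $\pi_1(\ov X)$ is trivial, then {\rm (b)} can be omitted.
\end{cor}

\dem
The set $\U=\prod_v\X(\O_v)$ is compact and open in $X(\A_f)$, and $\U\cap X(k)=\X(\O)$. So the closure of $\X(\O)$ is the compact set $C=\U\cap\ov{X(k)}$. By Theorem \ref{main} it is open in $\U\cap X(\A_f)^\fin$. Congruence classes form a base of the topology of $\U$. By compactness there is one ideal ${\mathfrak m}$ such that $C$ contains every point of $\U\cap X(\A_f)^\fin$ that is congruent modulo ${\mathfrak m}$ to a point of $C$. Each point of $C$ is congruent to a point of $\X(\O)$, which gives the first statement. In the abelian case we use the inclusions $\ov{X(k)}\subset X(\A_f)^\br\subset X(\A_f)^\fin$.
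\enddem

\begin{cor}
Let $\X$ be as in Corollary $\ref{model}$, with $\pi_1(\ov X)=1$. If $\X(\O)$ is not empty, then it is not a thin subset of $X(k)$.
\end{cor}

\dem
By Corollary \ref{model}, $\X(\O)$ is dense in $\prod_{v\nmid{\mathfrak m}}\X(\O_v)$. This is impossible for a thin set, by the estimates for its reductions in \cite[\S3.6]{Se}.
\enddem

The theorem of Nori and Weisfeiler \cite{No,We} says the following. If $G\subset{\rm GL}_n$ is a semisimple simply connected $\Q$-group, then a finitely generated Zariski dense subgroup of $G(\Z)$ has open closure in $G(\A_f)$. The same is clearly true for $\G_a$. Here is a version for groups of automorphisms that need not be linear.

\begin{theo}
Let $k=\Q$ and $\pi_1(\ov X)=1$. Let $G_1,\ldots,G_r$ be $\Q$-groups acting on $X$, each equal to $\G_a$ or semisimple and simply connected. Suppose that they generate a group transitive on $X(\ov\Q)$. Let $\Ga_i\subset G_i(\Z)$ be finitely generated Zariski dense subgroups, and let $\Ga\subset{\rm Aut}(X)$ be the group they generate. Then for every $x\in X(\Q)$ the closure of the orbit $\Ga x$ is open in $X(\A_f)$.
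\end{theo}

\dem
By the remark at the end of Section \ref{one}, no archimedean condition is needed below. In the proof of Proposition \ref{homog} we can take the conjugating words in $\Ga$, since only Zariski density was used. Corollary \ref{local} then gives a dominating spray $E=X\times G$ such that $\Phi$ is surjective on $\Z_v$-points for almost all $v$. Here $G$ is a product of copies of the $G_i$, which act through $\Ga$-conjugates of the given actions.

Let $\Ga'\subset G(\Q)$ be the product of the corresponding copies of the $\Ga_i$. Then $s(y,\Ga')\subset\Ga y$ for all $y\in X(\Q)$. The closure of $\Ga'$ contains an open subgroup $K=\prod_vK_v$ of $G(\A_f)$.

Let $P$ lie in the closure of $\Ga x$. Choose $\Si$ so that for $v\notin\Si$ the point $P_v$ is integral, $K_v=G(\Z_v)$, and $\Phi$ is surjective on $\Z_v$-points. For $v\in\Si$ choose a neighbourhood $U_v$ of $P_v$ with $U_v\times U_v\subset\Phi(X(\Q_v)\times K_v)$. The neighbourhood $\U=\prod_{v\in\Si}U_v\times\prod_{v\notin\Si}\X(\Z_v)$ of $P$ contains a point $y\in\Ga x$. Then $\U\subset s(y,K)$, and this set lies in the closure of $\Ga x$.
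\enddem

\rems 1. Condition (a) of Corollary \ref{model} cannot be dropped. Affine quadric surfaces are geometrically simply connected and can have a Brauer--Manin obstruction to integral points, see \cite{CTX}.

2. We do not know whether condition (a) is always explained by the Brauer groups of the finite \'etale coverings of $X$. By Corollary \ref{model}, for a given model this is a question about the existence of one integral point in each of finitely many congruence classes.

\begin{thebibliography}{99}

\bibitem{AFKKZ} I. Arzhantsev, H. Flenner, S. Kaliman, F. Kutzschebauch and M. Zaidenberg. Flexible varieties and automorphism groups. {\it Duke Math. J.} {\bf 162} (2013) 767--823.

\bibitem{BD} M. Borovoi and C. Demarche. Manin obstruction to strong approximation for homogeneous spaces. {\it Comment. Math. Helv.} {\bf 88} (2013) 1--54.

\bibitem{Ch} C. Chevalley. Deux th\'eor\`emes d'arithm\'etique. {\it J. Math. Soc. Japan} {\bf 3} (1951) 36--44.

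\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A.N. Skorobogatov. {\it The Brauer--Grothendieck group}. Springer, 2021.

\bibitem{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu. Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms. {\it Compos. Math.} {\bf 145} (2009) 309--363.

\bibitem{Dem} C. Demarche. Obstructions de Brauer--Manin enti\`eres sur les espaces homog\`enes \`a stabilisateurs finis nilpotents. {\it Bull. Soc. Math. France} {\bf 145} (2017) 225--236.

\bibitem{Dio} J.L. Demeio. The \'etale Brauer--Manin obstruction to strong approximation on homogeneous spaces. {\it Trans. Amer. Math. Soc.} {\bf 375} (2022).

\bibitem{DSW} J.L. Demeio, S. Streeter and R. Winter. Weak weak approximation and the Hilbert property for degree two del Pezzo surfaces. {\it Proc. London Math. Soc.} {\bf 128} (2024).

\bibitem{DKZ} A. Dvorsky, S. Kaliman and M. Zaidenberg. Algebraic ellipticity of quartic double spaces. arXiv:2610.07260.

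\bibitem{Gr} M. Gromov. Oka's principle for holomorphic sections of elliptic bundles. {\it J. Amer. Math. Soc.} {\bf 2} (1989) 851--897.

\bibitem{EGA} A. Grothendieck. \'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$. {\it Publ. Math. IH\'ES} {\bf 28} (1966).

\bibitem{Ha00} D. Harari. Weak approximation and non-abelian fundamental groups. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 33} (2000) 467--484.

\bibitem{Ha08} D. Harari. Le d\'efaut d'approximation forte pour les groupes alg\'ebriques commutatifs. {\it Algebra Number Theory} {\bf 2} (2008) 595--611.

\bibitem{HS} D. Harari and A.N. Skorobogatov. Descent theory for open varieties. In: {\it Torsors, \'etale homotopy and applications to rational points}, London Math. Soc. Lecture Note Ser. {\bf 405}, 2013, 250--279. Statements are numbered as in the arXiv version of December 2010.

\bibitem{HSt} D. Harari and J. Stix. Finite descent obstruction and fundamental groups. In: {\it The arithmetic of fundamental groups, PIA 2010}, Springer, 2012, 147--162.

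\bibitem{KL} N.M. Katz and S. Lang. Finiteness theorems in geometric classfield theory. {\it Enseign. Math.} {\bf 27} (1981) 285--319.

\bibitem{Ko} J. Koll\'ar. The Lefschetz property for families of curves. {\it Contemp. Math.} {\bf 654} (2015) 143--154.

\bibitem{Ku} Y. Kusakabe. Surjective morphisms onto subelliptic varieties, arXiv:2212.06412; On the fundamental groups of subelliptic varieties, preprint, 2022.

\bibitem{Mi} Kh.P. Minchev. Strong approximation for varieties over algebraic number fields. {\it Dokl. Akad. Nauk BSSR} {\bf 33} (1989) 5--8.

\bibitem{No} M.V. Nori. On subgroups of ${\rm GL}_n({\bf F}_p)$. {\it Invent. Math.} {\bf 88} (1987) 257--275.

\bibitem{PR} V. Platonov and A. Rapinchuk. {\it Algebraic groups and number theory}. Academic Press, 1994.

\bibitem{CG} J.-P. Serre. {\it Galois cohomology}. Springer, 1997.

\bibitem{Se} J.-P. Serre. {\it Topics in Galois theory}. Jones and Bartlett, 1992.

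\bibitem{SD} P. Swinnerton-Dyer. Weak approximation and $R$-equivalence on cubic surfaces. In: {\it Rational points on algebraic varieties}, Progr. Math. {\bf 199}, Birkh\"auser, 2001, 357--404.

\bibitem{We} B. Weisfeiler. Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups. {\it Ann. of Math.} {\bf 120} (1984) 271--315.

\end{thebibliography}
\end{document}
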